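\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newcommand{\nextpar}[1]{\medskip\noindent\textit{#1}.\ }
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\be}{\mathbf e}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{An h-principle for the Euler equations at Onsager's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

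\begin{document}

\begin{abstract}
Choffrut's h-principle approximates strong subsolutions of the incompressible Euler equations by solutions with H\"older exponent below $\frac1{10}$. In three dimensions, later work reached all strict subsolutions and all exponents below $\frac13$. We prove the h-principle on $\T^3$ with exponent exactly $\frac13$. The kinetic energy can be any positive Lipschitz function, and the local energy dissipation can be any bounded function compatible with it. Both regularity conditions are necessary. In particular, the endpoint case of Onsager's conjecture holds. When the dissipation vanishes, the h-principle holds, and uniqueness fails, with an exponent larger than $\frac13$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Euler equations and the h-principle}

We study weak solutions of
\begin{equation}\label{Euler}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
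\end{equation}
on $\T^3\times[0,T]$. A bounded solution has a \textbf{kinetic energy} $e(t)=\fint|v|^2\,dx$ and a \textbf{local dissipation} $\cD$, the distribution defined by
\begin{equation}\label{local}
\partial_t\tfrac{|v|^2}2+\dv\big((\tfrac{|v|^2}2+p)v\big)=-\cD .
\end{equation}
They are related by $e'=-2\fint\cD\,dx$.

\nextpar{Anomalous dissipation}
If $v\in L^\infty_tC^\beta_x$ with $\beta>\frac13$, then $\cD=0$ \cite{CET,DR}. For $\beta=\frac13$, the formula of Duchon and Robert \cite{DR} gives $\cD\in L^\infty$. Onsager \cite{On} predicted that dissipation does occur at this regularity.

Following the work of De Lellis and Sz\'ekelyhidi \cite{DS13,DS14}, Isett \cite{Is18} constructed nonconservative solutions for every $\beta<\frac13$. The closest approach to the endpoint that we know is \cite{IsEnd}, where the modulus of continuity is $r^{1/3}\exp\big(C\sqrt{\log r^{-1}\log\log r^{-1}}\big)$. The endpoint itself is listed as open in \cite{IsEnd,Dr}. Under the condition $\cD\ge0$, the known H\"older range is $\beta<\frac17$ \cite{DK}, after \cite{Is22}. In $L^3$-based spaces it is $\beta<\frac13$ \cite{GKN}.

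\nextpar{Subsolutions}
A \textbf{strict subsolution} is a triple $(v_0,R_0,p_0)$ on $\T^3\times[0,T]$ with
\[
\partial_tv_0+\dv(v_0\otimes v_0+R_0)+\nabla p_0=0,\qquad\dv v_0=0,\qquad R_0=R_0^\top>0 .
\]
We take $v_0,p_0$ smooth, and $R_0$ the sum of a smooth tensor and $f(t)\Id$ with $f$ Lipschitz. The energy of the subsolution is $e(t)=\fint(|v_0|^2+\tr R_0)\,dx$. An h-principle asserts that subsolutions are weak limits of solutions with the same energy.

Choffrut \cite{Ch} proved this for $\beta<\frac1{10}$ in dimensions two and three. In dimension three he assumed that the subsolution is strong, that is, $R_0<\frac12(\tr R_0)\Id$. Daneri and Sz\'ekelyhidi \cite{DaS} removed this assumption and reached $\beta<\frac15$. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} reached $\beta<\frac13$.

\nextpar{The method}
In these schemes the product $\|R\|_0\|\nabla v\|_0$ of the stress error and the velocity gradient grows at each step. To reach $C^{1/3}$ it must stay bounded. Only the work $R:\nabla v$ is tied to the dissipation, however. We keep the local energy balance exact, and show that the product can be made to \emph{decrease} as long as it is much larger than $\|\cD\|_0$. Each step adds three layers.
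\begin{enumerate}
\item A shear flow whose shear vanishes nowhere. It serves as a reservoir of energy.
\item Pulses which grow on this shear from a negligible size and then decay again. They cancel the old errors to high order. Their polarization is steered by a stress which does no work.
\item Waves which are tilted by the shear of the pulses. They supply the steering stress and are cheap to switch on and off. Their gain outweighs the losses in the first two layers.
\end{enumerate}

Several ingredients are borrowed. An energy balance with an unresolved current is used in \cite{Is22,DK}. Separating waves in time and correcting the resulting oscillation follows \cite{CL,GR}. Sheared waves go back to Kelvin and Orr \cite{Orr}. Amplification of an oscillation by a coarser flow is used in \cite{CM}. Pulses amplified by a shear supply a prescribed stress in OpenAI's forced Navier--Stokes blowup construction, see \cite{LR}; there they are damped by viscosity. Other sources are named where they are used.

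\subsection{Statement of results}

\begin{theorem}[h-principle]\label{main}
There is $\beta_*>\frac13$ with the following property. Let $(v_0,R_0,p_0)$ be a strict subsolution with energy $e$. Let $\cD\in L^\infty(\T^3\times[0,T])$ satisfy $e'=-2\fint\cD\,dx$, and let $\sigma>0$. Then there is a weak solution
\[
v\in C^{1/3}(\T^3\times[0,T])
\]
of \eqref{Euler} with kinetic energy $e$ and local dissipation $\cD$, such that
\[
\sup_t\big(\|v-v_0\|_{H^{-1}}+\|v\otimes v-v_0\otimes v_0-R_0\|_{H^{-1}}\big)<\sigma .
\]
If $\cD=0$, one can take $v\in C^{\beta_*}(\T^3\times[0,T])$.
\end{theorem}

The choice $\cD=-e'/2$ is always allowed. The exponent $\frac13$ is optimal whenever $\cD\neq0$.

\begin{corollary}[The endpoint of Onsager's conjecture]\label{endpoint}
A positive function is the kinetic energy of a $C^{1/3}$ solution if and only if it is Lipschitz. A distribution is the local dissipation of a $C^{1/3}$ solution if and only if it belongs to $L^\infty$.
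\end{corollary}

\begin{corollary}[Nonuniqueness above $\frac13$]\label{nonunique}
There are two distinct solutions in $C^{\beta_*}(\T^3\times[0,T])$ with the same initial datum. Both conserve energy locally.
\end{corollary}

\noindent\textbf{Remark.} Nonuniqueness above $\frac13$ was known with an external force \cite{BHP}. In \cite{CZZ} the data have H\"older exponent close to $1$, but the solutions are constructed in $C_tL^2_x$. Our $\beta_*$ is very close to $\frac13$, and we do not determine the best value. The proof uses three dimensions. It does not improve the two-dimensional results of \cite{Ch,GR,DLY}.

\section{Proof of Theorem~\ref{main}}

\subsection{Notation}

Periodic functions are regarded as functions on $\R^3$. We write $\|\cdot\|_0$ for the supremum norm, and $[\cdot]_\beta$ for the spatial H\"older seminorm, uniformly in time. Further,
\[
\nabla v=(\partial_jv_i),\qquad D_t=\partial_t+v\cdot\nabla,\qquad a\odot b=\tfrac12(a\otimes b+b\otimes a).
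\]
The spatial Fourier multiplier $P_\mu$ has a smooth radial symbol, equal to $1$ at frequencies $\le\mu/6$ and to $0$ at frequencies $\ge\mu/3$. The operator $\cR$ of \cite{DS13} is a multiplier of order $-1$ such that $\cR f$ is symmetric and $\dv\cR f=f-\fint f$.

\nextpar{States}
A \textbf{state} with dissipation $\cD$ is a bounded quadruple $(v,R,\kappa,\varphi)$, with $v$ divergence free and Lipschitz in $x$ and $R$ symmetric, such that for some $p$
\begin{equation}\label{state}
D_tv+\dv R+\nabla p=0,\qquad D_t\kappa+R:\nabla v+\dv\varphi=-\cD .
\end{equation}
No sign is imposed on $R$ or $\kappa$. Given the first equation, the second is equivalent to
\begin{equation}\label{total}
\partial_t(\tfrac{|v|^2}2+\kappa)+\dv\big((\tfrac{|v|^2}2+\kappa+p)v+Rv+\varphi\big)=-\cD .
\end{equation}
Put $\cE(t)=\fint(\frac12|v|^2+\kappa)\,dx$. Two states are \textbf{equivalent} if they have the same $\cD$ and the same $\cE$.

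Adding a constant to $\kappa$ gives another state. Adding a function times $\Id$ to $R$ gives an equivalent state. So does, for a regular vector field $Y$, the substitution
\begin{equation}\label{moveY}
(\kappa,\varphi)\mapsto(\kappa+\dv Y,\ \varphi-D_tY+Y\cdot\nabla v).
\end{equation}
Passing to a velocity unit $V$ and a length unit $\ell$, with time unit $\ell/V$, divides $v,R,\kappa,\varphi,\cD$ by $V,V^2,V^2,V^3,V^3/\ell$ respectively.

\nextpar{Truncation}
Let $\eta$ be the kernel of $P=P_\mu$. Write $F^\circ=F(y)-PF(x)$ and $\{G\}=\int\eta(x-y)G\,dy$. Applying $P$ to the momentum equation and to \eqref{total}, as in \cite{Ge}, shows that
\begin{equation}\label{trunc}
\begin{gathered}
Pv,\qquad PR+\{v^\circ\otimes v^\circ\},\qquad P\kappa+\tfrac12\{|v^\circ|^2\},\\
P\varphi+\{(\tfrac12|v^\circ|^2+\kappa^\circ+p^\circ)v^\circ+R^\circ v^\circ\}
\end{gathered}
\end{equation}
is a state with dissipation $P\cD$ and the same $\cE$. All its frequencies are at most $\mu$.

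\subsection{The iterative scheme: Proposition~\ref{step}}

\begin{proposition}\label{step}
There is an integer $m\ge10$ such that the following holds for every sufficiently small $\eps$ with $1/\eps\in\mathbb N$. Put $V=\eps^m$ and $c_*=\frac32\eps^{-2}(1+\eps^{1/4})$.

Consider a state with spatial period in $2\pi\mathbb N$, on a time interval $I=[0,|I|]$ with $|I|\geq1$. Assume that $v,R,\kappa,\varphi,\cD$ have frequencies at most $1$, and that
\[
\|\nabla v\|_0,\ \|R\|_0,\ \|\kappa\|_0,\ \|\varphi\|_0\le1,\qquad[v]_{2/5}\le V^{-3},\qquad\|\cD\|_0\le V^6 .
\]
Then there is a state with the same dissipation, with $\cE'=\cE+c_*$ and with frequencies at most $\eps V^{-3}$, such that
\[
\|v'-v\|_0\le\eps^{-2},\quad\|\nabla v'\|_0\le\eps V^{-2},\quad\|R'\|_0,\ \|\kappa'\|_0\le V^2,\quad\|\varphi'\|_0\le\tfrac12V^3 .
\]
The new state on $[0,t]$ depends only on the old state on $[0,t+1]\cap I$.
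\end{proposition}

Here primes denote the new state. Note that $\|R'\|_0\|\nabla v'\|_0\le\eps$, and that the same $\eps$ serves at every step.

\subsection{Proof of Theorem~\ref{main}}

Assume the proposition and fix $\eps$. Choose $V_1>0$ small and put $V_q=V^{q-1}V_1$. Subtract $\frac23c_*\sum_qV_q^2\,\Id$ from $R_0$. This keeps $R_0$ positive and allows for the energy added by the iteration. In the next paragraph, $R_0$ and $e$ refer to the modified subsolution.

\nextpar{The first state}
We construct states with dissipation $\cD$ and $\cE=e/2$ in which $R,\kappa,\varphi$ are arbitrarily small, and $(v,v\otimes v)$ is arbitrarily close to $(v_0,v_0\otimes v_0+R_0)$ in $C_tH^{-1}$.

For bounded $g$ and $v$, the equation $D_t\kappa+\dv\varphi=-g$ is solved by
\begin{equation}\label{soft}
\kappa=-\int_0^tP_\mu g,\qquad\varphi=-\kappa v-\nabla\Delta^{-1}(1-P_\mu)g .
\end{equation}
Along a bounded sequence $g\rightharpoonup0$, with $v$ bounded, these fields can be made uniformly small. Indeed, fix $\mu$ large and use the Arzel\`a--Ascoli theorem.

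Let $\cD_1$ be $\fint\cD\,dx$ plus a space-time mollification of $\cD-\fint\cD\,dx$. With $\kappa_0=\frac12\tr R_0$, put
\[
\varphi_0=-\nabla\Delta^{-1}(\partial_t\kappa_0+v_0\cdot\nabla\kappa_0+R_0:\nabla v_0+\cD_1).
\]
The bracket has zero mean, so $(v_0,R_0,\kappa_0,\varphi_0)$ is a state with dissipation $\cD_1$. The field $\varphi_0$ is smooth, and it is bounded independently of the mollification.

We use the Mikado flows of \cite{DaS}, with prescribed third moments as in \cite{DK}. Let $\Phi$ be the inverse flow of $v_0$, let $F=(\nabla\Phi)^{-1}$, and put
\[
W(x,t,\xi)=\sum_ia_i(x,t)\psi_i(\xi)Fk_i .
\]
Here $k_i\in\Z^3$, and the $\psi_i\in C^\infty(\T^3)$ have zero mean and disjoint supports, with $k_i\cdot\nabla\psi_i=0$.

For six indices, take $k_i=\pm\be_1,\pm\be_2,\pm\be_3$, with $\fint\psi_i^3=1$ and $\fint\psi_i^2$ small. Choose smooth $a_i>0$ so that $\frac12\sum a_i^3|Fk_i|^2Fk_i=\varphi_0$. For the other indices, take $\fint\psi_i^2=1$ and $\fint\psi_i^3=0$. On a compact set of positive definite matrices one can write $S=\sum\Gamma_i(S)^2k_i\otimes k_i$ with finitely many $k_i\in\Z^3$ and smooth $\Gamma_i$ \cite{DaS}. This determines the remaining $a_i$ so that
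\[
\fint W\otimes W\,d\xi=R_0,\qquad\fint\tfrac12|W|^2W\,d\xi=\varphi_0 .
\]
The bound on $W$ is independent of the mollification.

Write $\psi_ik_i=\curl U_i$ and, for large $j\in\mathbb N$, set
\[
v=v_0+j^{-1}\curl\sum_ia_i\nabla\Phi^\top U_i(j\Phi)=v_0+W(x,t,j\Phi)+O(j^{-1}).
\]
Then $D_tv+\nabla p_0=f(x,t,j\Phi)+O(j^{-1})$, where $f$ has zero mean in $\xi$. Invert the divergence on each Fourier mode of $f$ to leading order, and apply $\cR$ to the remainder. This gives the first equation of \eqref{state} with $p=p_0$ and $R=O(j^{-1})$.

Hence $R:\nabla v$ is bounded. It equals $\partial_t\frac{|v|^2}2+\dv((\frac{|v|^2}2+p_0)v+Rv)$, which tends to $-\cD_1$ by the moment identities and \eqref{total}. Apply \eqref{soft} to $\cD-\cD_1$ and to $R:\nabla v+\cD_1$, choosing first $\cD_1$ and then $j$. We obtain a state with dissipation $\cD$ and small errors. Finally, $\cE-e/2$ is a small constant, which we subtract from $\kappa$.

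\nextpar{The iterates}
Truncate this state by \eqref{trunc} at a large integer frequency $1/\ell_1$. The terms in braces tend to zero uniformly as $\ell_1\to0$. For small $\ell_1$, the result therefore satisfies the hypotheses of Proposition~\ref{step} in the units $(V_1,\ell_1)$. We also require $\ell_1V_1^{-3}\sup_\mu\|P_\mu\cD\|_0\le V^6$.

Put $\ell_{q+1}=V^3\ell_q$ in general, and $\ell_{q+1}=\eps^{-1}V^3\ell_q$ if $\cD=0$. Let $\cD^q=P_{1/\ell_q}\cD$. Suppose that the $q$th state has dissipation $\cD^q$ and satisfies the hypotheses in the units $(V_q,\ell_q)$. Apply the proposition, and subtract $\nabla\Delta^{-1}(\cD^{q+1}-\cD^q)$ from the current. In these units, this field has size at most $CV^6\le V^3/2$.

The new state satisfies the hypotheses in the units $(V_{q+1},\ell_{q+1})$. Indeed, if $\cD\ne0$, the unit $V_q^3/\ell_q$ of dissipation does not change. Also $[v']_{2/5}\le2V^{-3}$, and the change of units multiplies this seminorm by at most $V^{1/5}\eps^{-2/5}\le\frac12$. The other bounds are immediate.

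\nextpar{Convergence}
In the original units,
\[
\|v_{q+1}-v_q\|_0\le\eps^{-2}V_q,\qquad\|\nabla v_q\|_0\le V_q/\ell_q,
\]
and $R_q,\kappa_q,\varphi_q\to0$ uniformly. Thus $v_q\to v$ uniformly, and the pressures converge in $L^2$. We can pass to the limit in \eqref{total}. The limit solves \eqref{Euler} and \eqref{local} and has the prescribed energy. Since $\|v-v_1\|_0\le2\eps^{-2}V_1$ and the energy is bounded, the $H^{-1}$ estimate holds for small $V_1$.

For $\ell_{q+1}\le|x-y|\le\ell_q$ we have $|v(x,t)-v(y,t)|\le CV_q$. This gives the spatial exponent $\frac13$, or $\beta_*=m/(3m-1)$ if $\cD=0$. A solution in $L^\infty_tC^\beta_x$, $0<\beta<1$, belongs to $C^\beta$ in space and time \cite{CDR}. \qed

\subsection{Proof of Corollary~\ref{endpoint}}

Necessity follows from \cite{DR}, as recalled above. For sufficiency, take $v_0=0$ and $R_0=\frac13e\,\Id$. If $e$ is given, put $\cD=-e'/2$. If $\cD$ is given, put $e=C-2\int_0^t\fint\cD$ with $C$ large. \qed

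\subsection{Proof of Corollary~\ref{nonunique}}

Take $\cD=0$ and $v_0=0$. Consider the two stresses $\Id$ and $\Id+f(t)\operatorname{diag}(1,-1,0)$, where $f$ is smooth, $0\le f\le f(T)=\frac12$, and $f=0$ on $[0,T/2]$. Run both constructions with the same parameters and profiles. The first states agree on $[0,T/2]$. For small $\ell_1$ we have $\sum\ell_q/V_q<T/4$, so the solutions agree on $[0,T/4]$. For small $\sigma$ they differ at time $T$. \qed

\section{Operations on states}

\subsection{Orders of magnitude}

The rest of the paper proves Proposition~\ref{step}. The parameters are
\begin{equation}\label{param}
a=\eps^{1/8},\qquad K=\eps^{-288},\qquad\lambda=\eps^{-2n},\qquad\gamma=K^{5/8}/\lambda,\qquad m=n+4,
\end{equation}
where $n$ is a large integer. We fix $n$ first and then let $\eps\to0$.

\nextpar{Constants}
The notation $A\lesssim B$ means $A\le C|\log\eps|^CB$. Constants may depend on $n$ and on the order of differentiation. They never depend on $\eps$, on the given state, on its period or on $I$. The exponents in $K^C$ and $\Lambda^C$ are absolute. The exponent in $\eps^{-C}$ may depend on $n$.

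With $\nabla_h=(\partial_1,\partial_2)$, we write
\begin{align*}
F=O_\Lambda(A)&\quad\text{if }\|\nabla^jF\|_0\lesssim A\Lambda^j\text{ for all }j,\\
F=O^h(A)&\quad\text{if }\|\nabla_h^i\nabla^jF\|_0\lesssim A\eps^i\text{ for all }i,j,
\end{align*}
and $O=O_1$. No time derivatives are included. A function is \textbf{negligible} if it is $O(\eps^j)$ for every $j$. All frequencies below lie between $\eps^C$ and $\eps^{-C}$.

\nextpar{Slow and fast functions}
A function is \textbf{slow} at frequency $\Lambda$ if it is $O_\Lambda(\eps^{-C})$. In that case $(1-P_\mu)F$ is negligible for $\mu\ge\eps^{-1/2}\Lambda$. A function is \textbf{fast} at frequency $\mu$ if it is slow at some frequency $\eps^{-C}$ and $P_{100\mu}F$ is negligible. The kernels of $(1-P_\mu)\cR$ and $(1-P_\mu)\nabla\Delta^{-1}$ have $L^1$ norm at most $C/\mu$.

For a profile $F(x,t,\xi)$ periodic in $\xi$, let $\av F$ be its mean and $F^\sim=F-\av F$. The operator $\partial_\xi^{-1}$ gives the primitive with zero mean. Suppose that $F$ and its $\xi$-derivatives are slow at frequency $\Lambda$. Suppose also that, on the support of $F$,
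\[
\nabla\phi=O_\Lambda(A\mu),\qquad|\nabla\phi|\ge100\mu,\qquad A\Lambda\le\eps\mu,
\]
where $A\ge1$. Then $F^\sim(x,t,\phi)$ is fast at frequency $\mu$, by repeated integration by parts. In particular, $P_\mu[F(x,t,\phi)]-\av F$ is negligible.

\nextpar{Tame states}
A state is \textbf{tame} at frequency $\Lambda$ if $\nabla v,R,\kappa,\varphi$ are slow at that frequency, $\cD$ has frequencies at most $\Lambda$, and $[v]_{2/5}\le\eps^{-C}$.

Let $\mathbb P$ be the Leray projector and let $\cK$ be the kernel of $-\mathbb P\dv$ on $\R^3$. It is a homogeneous distribution of degree $-4$, smooth away from the origin. With $\tilde v=v(x)-v(y)$, the momentum equation reads
\begin{equation}\label{accel}
D_tv(x)=\int\cK(x-y)\big(\tilde v\otimes\tilde v+R(y)\big)\,dy .
\end{equation}
So $D_tv$ and $\nabla p$ are slow in a tame state. If $\nabla v,R=O(1)$, differentiating \eqref{accel} gives $D_t\nabla v=O(1)$, since $\int_1^\infty\min(r,\eps^{-C}r^{2/5})r^{-2}\,dr\lesssim1$.

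All moments of positive order of the kernel of $P_\mu$ vanish. By Taylor's formula, truncating a tame state at $\mu\ge\eps^{-1/2}\Lambda$ gives an equivalent state which differs from it negligibly. By \eqref{state}, the change in $D_t\kappa$ is negligible too.

\subsection{Inserting a fast wave}

\begin{lemma}\label{insert}
Let a state be tame at frequency $\Lambda\le\eps\mu$, and let $P=P_\mu$. Let $w$ be divergence free, $\Sigma$ symmetric and $\pi$ scalar. Assume that $w,D_tw,\Sigma,\pi,D_t\pi$ are fast at frequency $\mu$. Put $f=D_tw+w\cdot\nabla v+\dv\Sigma$ and
\begin{gather*}
v'=v+w,\qquad R'=R+\Sigma-w\otimes w-(1-P)\cR f,\qquad\kappa'=\kappa+\pi-\tfrac12|w|^2,\\
\mathcal C=(\tfrac12|w|^2+\kappa')w+R'w,\qquad g=(D_t+w\cdot\nabla)\kappa'+R':\nabla v',\\
\varphi'=\varphi-P\mathcal C-(1-P)\nabla\Delta^{-1}g .
\end{gather*}
Then $(v',R',\kappa',\varphi')$ differs negligibly from a state equivalent to the given one.
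\end{lemma}

\begin{proof}
Truncate the state at $\eps^{1/2}\mu$, and apply $1-P_{10\mu}$ to $w,\Sigma,\pi$. All quantities in the statement change negligibly. For $D_tw$ and $D_t\pi$, note that once $v$ is truncated, the commutator $[v\cdot\nabla,P_{10\mu}]$ sees only frequencies below $4\mu$, and it is bounded in terms of $\nabla v$.

Now $f$ has no frequencies below $\mu$. Hence $\Sigma_1=\Sigma-\cR f$ satisfies $D_tw+w\cdot\nabla v+\dv\Sigma_1=0$, and the new momentum equation holds exactly. Multiplying this equation by $w$ and using \eqref{state}, we find
\[
g+\cD+\dv\varphi=\dv\mathcal C+\big(D_t\pi+\Sigma_1:\nabla v-w\cdot\dv R\big).
\]
The operator $P$ annihilates the bracket and fixes $\cD$ and $\varphi$. Therefore $g+\dv\varphi'=-\cD$. Finally, $\fint(v\cdot w+\pi)=0$, so $\cE$ is unchanged.
\end{proof}

\subsection{Adding a time derivative to the stress}

Call a state \textbf{layered} if it is tame at frequency $1$, its time interval has length at least $1/\eps$, and $v=\bar v+w$ with
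\[
\nabla\bar v=O_{\eps^2}(\eps^2),\qquad w=O^h(1),\qquad w_3=O^h(\eps),\qquad R,\kappa=O^h(a^2).
\]
We also require that $\bar v$ is divergence free and solves the first equation of \eqref{state} with a stress which is a constant plus $O(\eps)$.

In the coordinates $(\eps x_1,\eps x_2,x_3)$, the gradient of a layered velocity is $O(\eps)$. Transport over times $\lesssim1$ therefore preserves the classes $O^h$.

\begin{lemma}\label{timeder}
Consider a layered state and a symmetric tensor $N$.

\textup{(a)} Suppose that $N_{33}=0$ and $N,D_tN=O^h(\zeta)$, where $\zeta\le a^2$. Then there is an equivalent state with $v'-v=O^h(\zeta)$, $v_3'-v_3=O^h(\eps\zeta)$ and
\begin{align*}
R'&=R+D_tN-2\,\partial_3w\odot N\be_3+O^h(a^2\zeta),\\
\kappa'&=\kappa-\partial_3w\cdot N\be_3+O^h(a^2\zeta),\qquad\varphi'=\varphi+O^h(a^2\zeta).
\end{align*}

\textup{(b)} Suppose that $N=O_\Lambda(\zeta)$ and $D_tN=O_\Lambda(1)$, where $\Lambda\ge1/\eps$ and $\zeta\le1$. Then there is an equivalent state for which $v'-v$, $R'-R-D_tN$, $\kappa'-\kappa$ and $\varphi'-\varphi$ are $O_\Lambda(\Lambda^C\zeta)$.
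\end{lemma}

The proof is in the Appendix. Its main point is to bound the current uniformly in the period.

\section{Construction of the iterates}

\subsection{The shear}\label{shear}

\nextpar{A profile without critical points}
We use a variant of Kuiper's corrugation. Let $j_0$ be a zero of the Bessel function $J_0$. Choose smooth $2$-periodic functions $h_1,h_2$ such that $h_1$ vanishes near the even integers, $h_2$ vanishes near the odd integers, and at each point at least one of them equals $j_0$. The function
\[
\exp\big(ih_1(s)\cos\xi_1+ih_2(s)\cos\xi_2\big)
\]
is even on $\T^2$, has modulus one, and has mean $J_0(h_1)J_0(h_2)=0$.

Let $Z$ be a square partial sum of its Fourier series with $|Z|\ge\frac12$ for all $s$. Take an integer $n_*$ larger than three times the degree of $Z$, and put $\partial=\partial_{\xi_1}+n_*\partial_{\xi_2}$. Regard $\partial^{-1}Z$ as a map into $\R^2$. Its covariance matrix is positive definite: otherwise $Z$ would take values in a line and, having zero mean, would vanish somewhere. Multiplying by the inverse square root of this matrix gives a trigonometric polynomial $U(s,\xi_1,\xi_2)$ with
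\[
U\text{ odd in }\xi,\qquad\av{U\otimes U}=\Id_{2\times2},\qquad|\partial U|\ge c>0 .
\]

\nextpar{Adding the profile}
Suppose that a state is tame at frequency $1$ and satisfies
\begin{equation}\label{const}
\nabla v=O(1),\quad R=R^0+O(\eps),\quad\kappa=\tfrac12\tr R^0+O(\eps),\quad\varphi=O(\eps),
\end{equation}
with $R^0$ constant and diagonal. Let $(\mathbf n,\hat U)$ be either $(\be_1,U_1\be_3)$ or $(\be_3,U_1\be_1+U_2\be_2)$.

Pass to the length unit $\eps^2$, so that $\nabla v=O_{\eps^2}(\eps^2)$. Let $\phi_1,\phi_2$ solve $D_t\phi_i=0$ with datum $\mathbf n\cdot x$. Reset $\phi_1$ to this datum when $\eps t$ is even, and $\phi_2$ when $\eps t$ is odd. At such times $U(\eps t,\cdot)$ does not depend on the phase being reset. We have $\nabla\phi_i=\mathbf n+O_{\eps^2}(\eps)$. Set
\[
w=\curl\big[(\partial^{-1}\hat U)(\eps t,\phi_1,n_*\phi_2)\times\mathbf n\big]=\hat U+O(\eps).
\]
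By the choice of $n_*$, each nonconstant mode in a product of at most three factors $w$ has phase gradient at least $\frac12$.

Apply Lemma~\ref{insert} with $\mu=1/200$, $\Sigma=(w\otimes w)^\sim$ and $\pi=\frac12\tr\Sigma$. Since $D_tw$ and $w\cdot\nabla\phi_i$ are $O(\eps)$, so is $f$. Hence $R'=R^1+O(\eps)$, where $R^1=R^0-\av{\hat U\otimes\hat U}$ is diagonal. Oddness of $U$ gives $P\mathcal C=O(\eps)$. Also $(1-P)g=O(\eps)$, because $D_t\kappa'$ is slow and $R^1:(\partial\hat U\otimes\mathbf n)=0$. So the new state satisfies \eqref{const} with $R^1$ in place of $R^0$. If $\mathbf n=\be_3$, the bounds on $w$ and on the errors hold in $O^h$.

\nextpar{The working units}
Take the state of Proposition~\ref{step} and pass to the velocity unit $1/\eps$. Add $\Id$ to $R$ and $\frac32$ to $\kappa$. By Bernstein's inequality, \eqref{const} holds with $R^0=\Id$. Perform the construction first with $\mathbf n=\be_1$ and then with $\mathbf n=\be_3$.

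We now work with velocity unit $\eps^{-1}$ and length unit $\eps^4$. The state is layered, with $R,\kappa,\varphi=O^h(\eps)$ and $\cD=O^h(\lambda^{-3})$. Write the horizontal part of $\partial_3w$, for the second wave, as $Sf_1$ with $|f_1|=1$ and $c\le S\le C$. Complete $f_1$ to an orthonormal frame with $f_3=\be_3$ and $f_2=f_3\times f_1$. Then $S,f_i=O^h(1)$ and
\begin{equation}\label{frame}
\nabla v=Sf_1\otimes f_3+O^h(a^2),\qquad D_tS,\ D_tf_i=O^h(a^2).
\end{equation}
With the same $S$ and $f_i$, this remains true for every layered velocity within $O^h(a^2)$ of the present one. Finally, add $\frac32a^2$ to $\kappa$. This is the last change of $\cE$.

\subsection{The pulses}\label{pulses}

Let $v$ be any such layered velocity. Choose $L\in[\log^2\eps,2\log^2\eps]$ so that the time interval splits into \emph{cycles} of length $24L$. Divide each cycle into twelve \emph{slots} of length $2L$, with centres $t_1,\dots,t_{12}$.

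On the circle of horizontal directions, take an even number of equally spaced points $f_1^\nu$ with spacing comparable to $L^{-2}$. Take corresponding cutoffs $\chi_\nu\ge0$ with $\sum\chi_\nu^2=1$, such that cutoffs of equal parity have disjoint supports. Even $\nu$ are used in the first six slots and odd $\nu$ in the last six. In each group of six slots we use the angles
\[
\omega_j=\tfrac\pi3,\ -\tfrac\pi3,\ 0,\ 0,\ -\tfrac\pi3,\ \tfrac\pi3,\qquad\text{and put}\quad d_j^\nu=\cos\omega_j\,f_3+\sin\omega_j\,f_3\times f_1^\nu .
\]
Each pair $(j,\nu)$ in use carries one pulse. The pulses have disjoint supports, so we omit their indices and the sum over them.

\nextpar{Phase, polarization and amplitude}
Choose $k^0\in\lambda^{-1}\Z^3$ within $C/\lambda$ of $f_1^\nu\times d_j^\nu$. Let
\[
D_t\phi=0,\qquad\phi(\cdot,t_j)=k^0\cdot x,\qquad k=\nabla\phi .
\]
Let $b$ be the normalized projection of $d_j^\nu+\tanh(t-t_j)f_1^\nu$ onto $k^\perp$. Define $A$ by
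\[
D_tA=-\frac{b\otimes b:\nabla v}{1+\gamma}\,A,\qquad A(\cdot,t_j)=a\chi_\nu(f_1).
\]
On the support of $A$ we have $|f_1-f_1^\nu|\le CL^{-2}$. Since $D_tk=-(\nabla v)^\top k$, it follows from \eqref{frame} that $|k-k^0|\le CL^{-2}(1+|t-t_j|)$. Thus $b$ is well defined there. Up to an error of the same size,
\[
b\otimes b:\nabla v=S\cos\omega_j\,\frac{\tanh(t-t_j)}{1+\tanh^2(t-t_j)} .
\]
Hence $A\le Ca\,e^{-c|t-t_j|}$, and its derivatives decay in the same way up to logarithmic factors. In particular, $A$ is negligible for $|t-t_j|\ge L/2$. We cut it off in that region, so that it vanishes near the ends of the slot. We have $k,b=O^h(1)$ and $A=O^h(a)$.

\nextpar{The profile}
Given functions $B_j,\tilde B_j=O^h(1)$ with $B_j\ge cL$, put $\theta=A\vartheta$, where $\vartheta(x,t,\xi)$ is to solve
\begin{gather*}
D_t\vartheta=-\big[\vartheta\,b\cdot\nabla(A\vartheta)-\dv(Ab\,\partial_\xi^{-1}\vartheta)\,\partial_\xi\vartheta\big]^\sim,\\
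\vartheta(\cdot,t_j,\xi)=B_j^{1/2}\cos\xi+B_j^{-1}\tilde B_j\cos2\xi .
\end{gather*}
An approximate solution suffices. The right side contains the factor $A=O^h(a)$, so each Picard iteration improves the error by a factor $a$. We stop after a fixed number of iterations, when the error is $O^h(\lambda^{-3})$. The result is an even trigonometric polynomial with zero mean.

Write $\theta'=\partial_\xi\theta$ and $\Theta=\partial_\xi^{-1}\theta$. Then
\begin{equation}\label{theta}
D_t\theta+\frac{b\otimes b:\nabla v}{1+\gamma}\,\theta+\big[\theta\,b\cdot\nabla\theta-\dv(\Theta b)\theta'\big]^\sim=O^h(\lambda^{-3}).
\end{equation}
Set
\[
M=\av{\theta^2}\,b\otimes b,\qquad J=\tfrac{1+\gamma}2\av{\theta^3}\,b,
\]
and define the mismatches
\[
\hat R=R-M,\qquad\hat\kappa=\kappa-\tfrac{1+\gamma}2\tr M,\qquad\hat\varphi=\varphi-J .
\]
The fraction $\gamma$ is the energy reserved for the third layer. Multiply \eqref{theta} by $(1+\gamma)\theta$, average in $\xi$, and subtract from \eqref{state}. This gives
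\begin{equation}\label{mismatch}
D_t\hat\kappa+\hat R:\nabla v+\dv\hat\varphi=O^h(\lambda^{-3}).
\end{equation}

\subsection{Matching the errors}

\begin{lemma}\label{match}
There are an equivalent layered state, with velocity changed by $O^h(a^2)$, and data $cL\le B_j\le CL$ and $\tilde B_j=O^h(a)$, such that $\hat R,\hat\kappa,\hat\varphi=O^h(\lambda^{-2})$.
\end{lemma}

\begin{proof}
Suppose that
\begin{equation}\label{induct}
\hat R,\hat\kappa=O^h(a^2\zeta),\qquad\hat\varphi=O^h(a^3\zeta),\qquad\lambda^{-2}\le\zeta\le1 .
\end{equation}
This holds at the start, with $\zeta=1$ and no pulses. We show how to replace $\zeta$ by $a\zeta$. A number of repetitions depending only on $n$ then proves the lemma.

\nextpar{A linear problem}
Increments $\delta B_j,\delta\tilde B_j$, extended as constants along trajectories, produce to leading order
\[
\delta M=\tfrac12\,\delta B_jA^2\,b\otimes b,\qquad\delta J=\tfrac38\,\delta\tilde B_jA^3\,b .
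\]
Take components in the frame $(f_i)$, and put $H=\delta M-\hat R$. Define
\[
N_{33}=0,\qquad SN_{13}=\hat\kappa-\tfrac12\tr\delta M .
\]
Along each trajectory in a cycle $[t_-,t_+]$, let $S_0$ be the initial value of $S$. Solve, with zero initial data,
\begin{gather*}
D_tN_{23}=H_{23},\qquad D_tN_{12}=H_{12}+S_0N_{23},\\
D_tN_{22}=H_{22}-H_{33},\qquad D_tN_{11}=H_{11}-H_{33}+2SN_{13},\\
D_tY_i=\hat\varphi_i-\delta J_i\quad(i=2,3),\qquad D_tY_1=\hat\varphi_1-\delta J_1+S_0Y_3 .
\end{gather*}
We want these seven functions to vanish at $t_+$. The component $\delta M_{11}$ cancels in the equation for $N_{11}$. So the requirement is that the following quantities take prescribed values, which are $O^h(\zeta)$:
\begin{gather}
\int\frac{\delta M_{22}}{a^2},\quad\int\frac{\delta M_{33}}{a^2},\quad\int\frac{\delta M_{23}}{a^2},\quad\int\frac{\delta M_{12}+S_0(t_+-t)\delta M_{23}}{a^2L},\label{four}\\
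\int\frac{\delta J_2}{a^3},\quad\int\frac{\delta J_3}{a^3},\quad\int\frac{\delta J_1+S_0(t_+-t)\delta J_3}{a^3L}.\label{three}
\end{gather}
The integrals are taken along the trajectory over the cycle.

Use the same increments in slots $j$ and $j+6$, and put $d_j=(\sin\omega_j,\cos\omega_j)$. We use the estimates of Section~\ref{pulses} and $\sum\chi_\nu^2=1$, and ignore for the moment errors at most $C/L$ in the coefficients. The first three quantities in \eqref{four} are the entries of $\sum_{j\le6}x_jd_j\otimes d_j$, where $x_j=c_j\delta B_j$ and $c\le c_j\le C$. The fourth is a bounded multiple of the third, minus
\[
2S_0\sum_{j\le6}j\,x_j\sin\omega_j\cos\omega_j .
\]
The three different matrices $d_j\otimes d_j$ span the symmetric $2\times2$ matrices. Changing $x_1$ and $x_6$ by opposite amounts changes only the fourth quantity. So this linear map is onto.

In the same way, \eqref{three} reduces to $\sum y_jd_j$ and $\sum j\,y_j\cos\omega_j$, where $y_j=\tilde c_j\delta\tilde B_j$ and $c\le\tilde c_j\le C$. This map is onto as well.

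Surjectivity is uniform, so it survives the errors $C/L$. If $\mathcal A$ is either of the exact matrices, then $\mathcal A^\top(\mathcal A\mathcal A^\top)^{-1}$ is a bounded right inverse, and it is $O^h(1)$. We obtain $\delta B_j,\delta\tilde B_j=O^h(\zeta)$.

In the first step we also need positivity. The values prescribed in \eqref{four} are then $(24L,24L,0,0)+O^h(a)$. The choice $x_j=8L$ attains them up to a bounded error, because $\sum d_j\otimes d_j=3\,\Id$ and $1-2-5+6=0$. Correcting this error with the right inverse gives $cL\le B_j\le CL$. Moreover $\tilde B_j=O^h(a)$, since initially $\hat\varphi=O^h(\eps)$. All later increments are $O^h(a)$.

\nextpar{The correction}
The fields $N$ and $Y$ are continuous across cycles. They satisfy $N,D_tN=O^h(a^2\zeta)$ and $Y,D_tY=O^h(a^3\zeta)$. For the component $N_{13}$ we use \eqref{frame}, \eqref{mismatch} and the equation for $A$, which give
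\[
D_tN_{13}=H_{13}+O^h(a^3\zeta).
\]
Consequently
\begin{align*}
D_tN-2Sf_1\odot Nf_3&=H-H_{33}\Id+O^h(a^3\zeta),\\
D_tY-Y\cdot\nabla v&=\hat\varphi-\delta J+O^h(a^4\zeta).
\end{align*}
Apply \eqref{moveY}, then Lemma~\ref{timeder}(a), and add $H_{33}\Id$ to the stress. The new stress and energy error are $M+\delta M$ and $\frac{1+\gamma}2\tr(M+\delta M)$, up to $O^h(a^3\zeta)$. The new current is $J+\delta J+O^h(a^4\zeta)$.

Now recompute the pulses with the new velocity and the new data. The velocity has changed by $O^h(a^2\zeta)$. Subtracting the transport equations shows that $k,b,A/a$ change by $O^h(a^2\zeta)$. The change of $\vartheta$ is the transported change of its datum, up to $O^h(a\zeta)$. For the datum,
\[
\av{\vartheta^2}=\tfrac12B_j+\tfrac12\tilde B_j^2B_j^{-2},\qquad\av{\vartheta^3}=\tfrac34\tilde B_j .
\]
So $M$ changes by $\delta M+O^h(a^3\zeta)$, and $J$ by $\delta J+O^h(a^4\zeta)$. This gives \eqref{induct} with $a\zeta$.
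\end{proof}

Fix the state and the pulses given by the lemma. Use the frame $b_1=b$, $b_2=k/|k|$, $b_3=b_1\times b_2$. \emph{From now on, until the Appendix, components refer to this frame.}

The leading oscillatory force on the wave $\theta(x,t,\lambda\phi)b$ is the even profile
\[
G=D_t(\theta b)+\theta\,b\cdot\nabla v+\big[\theta\,b\cdot\nabla(\theta b)-\dv(\Theta b)\theta'b\big]^\sim .
\]
By \eqref{theta}, $G_1=O(\gamma)$. The other components will be balanced by a pressure and by the steering stress, with the odd profiles
\[
q_0=-|k|^{-1}\partial_\xi^{-1}G_2,\qquad r=-|k|^{-1}\partial_\xi^{-1}G_3 .
\]
We have $r,D_tr=O(1)$, using $D_t\nabla v=O(1)$. Also $|G_3|\lesssim A$, so $|r|\lesssim A|\sin\xi|$. On the other hand, $\vartheta$ is even and equals $B_j^{1/2}\cos\xi+O(a)$, with $B_j$ transported. Thus $|\theta'|\ge A|\sin\xi|$, and
\begin{equation}\label{rbound}
|r|\lesssim|\theta'|\le1 .
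\end{equation}

\subsection{The mean stress of the Orr waves}\label{orr}

Put $\varsigma=\gamma(c_0+c_1\cos\xi)\theta'^2$, where $c_0(x,t)$ and $c_1(x,t)$ are chosen so that
\begin{equation}\label{reserve}
3\av\varsigma=\gamma\av{\theta^2},\qquad3\av{\varsigma\theta}=\gamma\av{\theta^3}.
\end{equation}
After cancelling the powers of $A$, this is an almost diagonal linear system. Its solution is $c_0=\frac13+O(a)$, $c_1=O(a)$.

\nextpar{The fast time}
Choose $\tau\in[K/\lambda,2K/\lambda]$ so that $16\tau$ divides the length of the time interval. Put $s=t/\tau$, and let $\hat s\in[-1,1]$ be $s$ minus the nearest odd integer. Take an even $\chi\in C_c^\infty(-1,1)$ which equals $1$ on $[-\frac12,\frac12]$.

Let $\sum\tilde\chi_\nu^2=1$ be a lattice partition of unity on $\R^3$ of mesh $K^{-10}$. Divide it into eight classes, each with disjoint supports. The classes are active in turn, each for an $s$-interval of length $2$. Put
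\[
\Xi=\chi(\hat s)\sum_{\nu\text{ active}}\tilde\chi_\nu(b).
\]
We treat $s$ as an independent variable of period $16$, and write $[\,\cdot\,]$ for the mean in $s$. Then $[\Xi^2F(\hat s)]=\frac1{16}\int_{-1}^1\chi^2F$.

\nextpar{The waves}
The shear of a pulse is $\tau^{-1}\Gamma\,b_1\otimes b_2$, where $\Gamma=\tau\lambda|k|\theta'$. Thus $|\Gamma|$ is comparable to $K|\theta'|$. Put $\Gamma_+=1+|\Gamma|$. The wave vector and the velocity of an Orr wave are
\[
l=b_1-\Gamma\hat s\,b_2,\qquad o=\frac{\Gamma\hat s\,b_1+b_2}{1+\Gamma^2\hat s^2}.
\]
They satisfy
\begin{equation}\label{orrode}
o\cdot l=0,\quad|o|=|l|^{-1},\quad\partial_so+\Gamma o_2b_1=2\Gamma|l|^{-4}l,\quad\partial_s|o|^2=-2\Gamma o_1o_2 .
\end{equation}
Both $[\Xi^2o_2]$ and $[\Xi^2o_2^2]$ are comparable to $\Gamma_+^{-1}$. With the smooth square root $\varsigma^{1/2}=\gamma^{1/2}(c_0+c_1\cos\xi)^{1/2}\theta'$, define
\[
\alpha=\varsigma^{1/2}[\Xi^2o_2^2]^{-1/2},\qquad\alpha_3=\varsigma^{1/2}[\Xi^2]^{-1/2},\qquad
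\varrho=\frac{\big(1-\chi(K^{3/16}\theta')\big)r}{\lambda\,\alpha\alpha_3[\Xi^2o_2]} .
\]
On the support of $\varrho$ we have $|\theta'|\ge\frac12K^{-3/16}$. By \eqref{rbound},
\[
|\varrho|\lesssim K^{-1/8}|\theta'|^{-1/2}\lesssim K^{-1/32}.
\]
The wave profile, with a new periodic variable $y$, is
\begin{equation}\label{Z}
Z=\sqrt2\,\Xi\Big((\alpha o+\varrho\alpha_3b_3)\cos y+\sqrt{1-\varrho^2}\,\alpha_3b_3\cos3y\Big).
\end{equation}
Its mean stress is
\[
\cM=\fint Z\otimes Z\,dy=\Xi^2\big(\alpha^2o\otimes o+\alpha_3^2\,b_3\otimes b_3+2\varrho\alpha\alpha_3\,o\odot b_3\big).
\]
By construction $[\cM_{22}]=[\cM_{33}]=\varsigma$. Also $[\cM_{13}]=0$, because $o_1$ is odd in $\hat s$.

\nextpar{The corrector}
Define a new symmetric tensor $N(x,t,\xi,s)$ by
\begin{gather*}
N_{22}=0,\qquad\tau^{-1}\Gamma N_{12}=\tfrac32\varsigma-\tfrac12\tr\cM,\\
\partial_sN_{23}=\tau(\cM_{23}-[\cM_{23}]),\qquad\partial_sN_{13}=\Gamma N_{23}+\tau\cM_{13},\\
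\partial_sN_{33}=\tau(\cM_{33}-\cM_{22}),\qquad\partial_sN_{11}=\tau(3\varsigma-2\cM_{22}-\cM_{33}).
\end{gather*}
We take primitives with zero mean in $s$. Each of the last four right sides then has zero mean, so $N$ is periodic. The division by $\Gamma$ is harmless, since $\varsigma$ and $\tr\cM$ contain the factor $\theta'^2$.

Comparing components and using \eqref{orrode}, we obtain
\begin{equation}\label{key}
2\lambda^{-1}r\,b_2\odot b_3+\tau^{-1}\big(\partial_sN-2\Gamma\,b_1\odot Nb_2\big)=\cM-\cM_{22}\Id+E .
\end{equation}
The only nonzero components of the symmetric tensor $E$ are
\[
E_{12}=-\Gamma^{-1}\Xi\,\partial_s\Xi\,(\alpha^2|o|^2+\alpha_3^2),\qquad E_{23}=\lambda^{-1}\chi(K^{3/16}\theta')\,r .
\]
Where $\partial_s\Xi\ne0$, we have $|\hat s|\geq\frac12$, and hence
\begin{equation}\label{ends}
|l|\ge c\,\Gamma_+,\qquad|\alpha o|+|\alpha_3|\lesssim\gamma^{1/2}|\theta'| .
\end{equation}
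It follows that
\begin{equation}\label{E}
|E_{12}|\lesssim\gamma/K,\qquad|E_{23}|\lesssim K^{-3/16}\lambda^{-1},\qquad|E_{23}\alpha_3|\lesssim K^{-3/8}\gamma^{1/2}\lambda^{-1}.
\end{equation}

\section{Proof of Proposition~\ref{step}}

\subsection{Inserting the pulses}

For a profile in $(x,t,\xi,s)$, write $F=\tilde O(\zeta)$ if its derivatives of order $j$ in $(x,\xi,s)$ are $\lesssim\zeta K^{C(j+1)}$ for all $j$. The formulas above give
\[
Z=\tilde O(\lambda^{-1/2}),\qquad\cM=\tilde O(\lambda^{-1}),\qquad N=\tilde O(\lambda^{-2}).
\]
The same bounds hold after applying $D_t$ at fixed $(\xi,s)$. Profiles are evaluated at $\xi=\lambda\phi$ and $s=t/\tau$.

First apply Lemma~\ref{timeder}(b) to $\av N$, and apply \eqref{moveY} with $Y=-\av{\theta Nb}$. The velocity changes by $\tilde O(\lambda^{-2})$. We keep all profiles and phases as they are. By Lemma~\ref{match}, the state is now tame at frequency $K^C$ and satisfies, up to $\tilde O(\lambda^{-2})$,
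\begin{equation}\label{prepared}
R=M+\tau^{-1}\partial_s\av N,\qquad\kappa=\tfrac{1+\gamma}2\tr M,\qquad\varphi=J+\tau^{-1}\partial_s\av{\theta Nb}.
\end{equation}

Put $W=\theta b$, $h=\lambda|k|Nb_2$ and $W_2=-\partial_\xi h$. Note that $h\perp k$. The wave is
\[
w=\lambda^{-1}\curl\Big(\partial_\xi^{-1}(W+W_2)\times\frac k{|k|^2}\Big)=W+\lambda^{-1}W_1+W_2+\tilde O(\lambda^{-2}).
\]
Here $W_1=\curl_x(\Theta\,b\times k/|k|^2)$ is odd in $\xi$, and $k\cdot W_1=-\dv(\Theta b)$. Let $R^\sharp$ be the left side of \eqref{key} plus $\lambda^{-1}q_0\Id$, and let $\kappa^\sharp=\frac12\tr\cM$. Equivalently,
\begin{align*}
R^\sharp&=\lambda^{-1}(2r\,b_2\odot b_3+q_0\Id)+\tau^{-1}\partial_sN-2\,\partial_\xi W\odot h,\\
\kappa^\sharp&=\tfrac32\varsigma-\partial_\xi W\cdot h .
\end{align*}
Apply Lemma~\ref{insert} with $\mu=\lambda/200$, $\Sigma=(w\otimes w+R^\sharp)^\sim$ and $\pi=(\frac12|w|^2+\kappa^\sharp)^\sim$.

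\nextpar{The force}
Up to $\tilde O(\lambda^{-1})$,
\begin{align*}
D_tw+w\cdot\nabla v+(w\cdot\nabla w)^\sim&=G+\tau^{-1}\partial_sW_2,\\
\dv(R^\sharp)^\sim=\lambda\,\partial_\xi R^\sharp k&=-G_2b_2-G_3b_3-\tau^{-1}\partial_sW_2 .
\end{align*}
Since $G_1=O(\gamma)$, we get $f=\tilde O(\lambda^{-1})$.

\nextpar{The means}
Up to $\tilde O(\lambda^{-2})$, the three means
\[
\av{w\otimes w+R^\sharp},\qquad\av{\tfrac12|w|^2+\kappa^\sharp},\qquad\av{(\tfrac12|w|^2+\kappa^\sharp)w+R^\sharp w}
\]
equal the three right sides in \eqref{prepared}. Indeed, the terms linear in $W_1,r,q_0$ are odd and have zero mean. The terms with $\varsigma$ are given by \eqref{reserve}. The terms linear in $h$ are the $\xi$-derivatives of, respectively,
\[
-2W\odot h,\qquad-W\cdot h,\qquad-(W\cdot h)W-\tfrac12|W|^2h .
\]
Hence $R'-R^\sharp$, $\kappa'-\kappa^\sharp$ and $\varphi-P\mathcal C$ are $O_{\lambda K^C}(K^C\lambda^{-2})$.

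\nextpar{The work}
Up to $\tilde O(\lambda^{-1})$,
\[
(D_t+w\cdot\nabla)\kappa^\sharp=-\tau^{-2}\Gamma\,\partial_sN_{12},\qquad R^\sharp:\nabla v'=\tau^{-1}\Gamma R^\sharp_{12}=\tau^{-2}\Gamma\,\partial_sN_{12}.
\]
These terms cancel. The steering stress does not appear, because it has no $12$ component. Moreover, $D_t(\kappa'-\kappa^\sharp)$ is slow. Thus $(1-P)g=O_{\lambda K^C}(K^C\lambda^{-1})$.

Use \eqref{key} and remove the multiple of $\Id$ from the stress. We have reached an equivalent state, again called $(v,R,\kappa,\varphi)$, which is tame at frequency $\lambda K^C$ and satisfies
\begin{equation}\label{second}
\begin{gathered}
R-\cM-E,\quad\kappa-\tfrac12\tr\cM,\quad\varphi\ =\ O_{\lambda K^C}(K^C\lambda^{-2}),\\
\nabla v=\tau^{-1}\Gamma\,b_1\otimes b_2+O_{\lambda K^C}(K^C).
\end{gathered}
\end{equation}
For this velocity, $\lambda D_t\phi=O_{\lambda K^C}(K^C)$. So $D_t$ acts on our profiles as $\tau^{-1}\partial_s$, plus terms which cost only a factor $K^C$.

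\subsection{Inserting the Orr waves}

Put $\lambda_1=\lambda/(K\gamma^{1/2})=\lambda^{3/2}K^{-21/16}$. Then
\begin{equation}\label{scales}
(\tau\lambda_1)^{-1}\le\gamma^{1/2},\qquad\lambda/\lambda_1=K\gamma^{1/2}.
\end{equation}
We take $n$ so large that each factor $K^C\lambda^{-1/2}$ arising below is at most $K^{-20}$. There are finitely many such factors, and their exponents $C$ do not depend on $n$.

\nextpar{The phase}
For each active $\nu$, choose $b^\nu\in\lambda_1^{-1}\Z^3$ within $CK^{-10}$ of the support of $\tilde\chi_\nu$. Let $\Phi$ be the inverse flow of the velocity in Lemma~\ref{match}, starting at the time when $\hat s=0$. On the support of $\tilde\chi_\nu(b)$, put
\[
\psi=b^\nu\cdot(\Phi-\tau\hat s\,\theta b).
\]
The terms $\theta b$ cancel in the material derivative. Therefore
\[
D_t\psi=O_{\lambda K^C}(K^C/\lambda),\qquad|\nabla\psi-l|+\tau|D_t(\nabla\psi-l)|\lesssim K^{-9}.
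\]
Evaluate \eqref{Z} at $y=\lambda_1\psi$, and set
\[
w=\lambda_1^{-1}\curl\Big(\partial_y^{-1}Z\times\frac{\nabla\psi}{|\nabla\psi|^2}\Big).
\]
Its principal part is the projection of $Z$ onto $(\nabla\psi)^\perp$, and the remainder is $\lesssim K^C/\lambda$. We have $Z\perp l$, $|Z|\lesssim(K\gamma)^{1/2}$ and $|l||\partial_yZ|\lesssim\gamma^{1/2}\Gamma_+$. Hence
\begin{equation}\label{w3}
|w-Z|\lesssim K^{-8}\gamma^{1/2},\qquad|\nabla w-\lambda_1\partial_yZ\otimes l|\lesssim K^{-8}\lambda .
\end{equation}
The principal part of $\nabla(v+w)$ is
\[
\mathcal G=\tau^{-1}\Gamma\,b_1\otimes b_2+\lambda_1\partial_yZ\otimes l,\qquad|\mathcal G|\lesssim\lambda\Gamma_+/K\lesssim\lambda .
\]

\nextpar{Estimate on the stress}
Since $\dv w=0$, we have $|\lambda_1w\cdot\nabla\psi|\lesssim K^C\lambda^{1/2}$, and so $|w\cdot\nabla w|\lesssim K^C$. Let $\dot Z$ denote \eqref{Z} with $\Xi$ replaced by $\partial_s\Xi$. By \eqref{orrode} and \eqref{second},
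\[
\tau(D_tw+w\cdot\nabla v)=\dot Z+2\sqrt2\,\Xi\alpha\Gamma|l|^{-4}l\cos y,
\]
up to an error $\lesssim K^{-7}\gamma^{1/2}$. We cancel the two terms with
\[
Q=-\frac{2\,\partial_y^{-1}\dot Z\odot l}{\tau\lambda_1|l|^2},\qquad q=-\frac{2\sqrt2\,\Xi\alpha\Gamma}{\tau\lambda_1|l|^4}\sin y .
\]
The gain occurs here. The wave is switched on and off only when it is strongly sheared. By \eqref{ends} and \eqref{scales},
\[
|Q|\lesssim\gamma|\theta'|/\Gamma_+\lesssim\gamma/K .
\]

Apply Lemma~\ref{insert} with $\mu=\lambda_1/200$, $\Sigma=(w\otimes w)^\sim+Q+q\,\Id$ and $\pi=\frac12(|w|^2)^\sim$. Means now refer to $y$. Then $|f|\lesssim K^{-7}\gamma^{1/2}/\tau$, so $|(1-P)\cR f|\lesssim K^{-7}\gamma$. By \eqref{second} and \eqref{w3},
\begin{equation}\label{R3}
|R'-E-Q-q\,\Id|+|\kappa'|\lesssim K^{-7}\gamma .
\end{equation}

\nextpar{Estimate on the current}
Consider first $P\mathcal C$. The wave has only odd harmonics, so $\av{|w|^2w}=0$. Its principal part consists of cosines, while $Q$ and $q$ consist of sines. Thus $|\av{(Q+q\,\Id)w}|\lesssim K^C\lambda^{-2}$. Slow multiples of $w$ have zero mean. The term with $\cR f$ remains, and we find $|P\mathcal C|\lesssim K^{-6}\gamma^{3/2}$.

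Next consider $g$. The function $D_t\kappa'$ is slow. By \eqref{second}, \eqref{w3} and \eqref{R3}, the rest of $g$ equals $(E+Q):\mathcal G$ up to an error $\lesssim K^{-7}\gamma\lambda$. By \eqref{scales}, this error contributes $\lesssim K^{-6}\gamma^{3/2}$ to $\varphi'$.

The mean of $(E+Q):\mathcal G$ is slow. Its other modes are finitely many terms $Fe^{ij\lambda_1\psi}$. Each equals $-\Delta\big(F|j\lambda_1\nabla\psi|^{-2}e^{ij\lambda_1\psi}\big)$, up to an error $\lesssim K^C\lambda^{-1/2}$. It therefore contributes to $\varphi'$, pointwise,
\[
\lesssim\frac{|F|}{\lambda_1|l|}+K^C\lambda^{-2}.
\]
On the supports of $Q$ and $E_{12}$ we have $|l|\ge c\,\Gamma_+$. These two tensors thus contribute
\[
\lesssim\frac\gamma K\cdot\frac{\lambda\Gamma_+}K\cdot\frac1{\lambda_1\Gamma_+}=\frac{\gamma^{3/2}}K=\lambda^{-3/2}K^{-1/16}.
\]
The component $E_{23}$ meets only $\mathcal G_{32}=\lambda_1l_2\,\partial_yZ_3$, because $l_3=0$. By \eqref{E}, it contributes
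\[
\lesssim|E_{23}\alpha_3|\lesssim\lambda^{-3/2}K^{-1/16}.
\]

Remove $q\,\Id$ from the stress. The final state is tame at frequency $K\lambda_1$, and
\begin{equation}\label{final}
\|\nabla v'\|_0\lesssim\lambda,\qquad\|R'\|_0+\|\kappa'\|_0\lesssim K^{-3/16}\lambda^{-1},\qquad\|\varphi'\|_0\lesssim K^{-1/16}\lambda^{-3/2}.
\end{equation}
The sum of all velocity perturbations is $\lesssim1$.

\section{Fixing the parameters}

The integer $n$ has been chosen above, independently of $\eps$. Return to the units of Proposition~\ref{step}. This multiplies velocities by $\eps^{-1}$ and lengths by $\eps^4$. By \eqref{param} and \eqref{final},
\begin{gather*}
\|v'-v\|_0\lesssim\eps^{-1},\qquad\|\nabla v'\|_0\lesssim\eps^{-2n-5},\\
\|R'\|_0+\|\kappa'\|_0\lesssim\eps^{2n+52},\qquad\|\varphi'\|_0\lesssim\eps^{3n+15}.
\end{gather*}
With $V=\eps^{n+4}$, the required bounds are $\eps^{-2}$, $\eps^{-2n-7}$, $\eps^{2n+8}$ and $\frac12\eps^{3n+12}$. Each has a positive power of $\eps$ to spare, which absorbs the constants and the logarithms.

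The state is tame at frequency $\eps^{-3n+86}$. Truncating it at $\eps V^{-3}=\eps^{-3n-11}$ changes it negligibly.

Every operation preserved $\cD$. Only the two constants added in Section~\ref{shear} changed $\cE$, and their sum in the present units is $c_*$. Finally, we used a bounded number of operations, and each involves data within time $C/\eps$ in the units in which it was performed. In the present units, these times add up to at most $C\eps<1$. This proves Proposition~\ref{step}. \qed

\appendix

\section{Proof of Lemma~\ref{timeder}}

We prove (a), and indicate the changes for (b) at the end.

\nextpar{An identity}
Let $\eta$ be either the Dirac mass or a centred Gaussian of integral one, and put $\cK^\eta=\eta*\cK$. In the following integrals, $\cK^\eta N$ stands for the vector $\cK^\eta(x-y)N(y)$, and $\tilde v=v(x)-v(y)$. Define
\begin{gather*}
u=\int\cK^\eta N\,dy,\qquad X=2\int\tilde v\odot\cK^\eta N\,dy,\qquad Q=\eta*D_tN-X,\\
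\Psi=\int\big(\tfrac12|\tilde v|^2\Id+\tilde v\otimes\tilde v\big)\cK^\eta N\,dy,\qquad\kappa_1=-N:(\eta*\nabla v),\\
H(x,y)=\big(\tilde v\otimes\tilde v+R(x)\big):\nabla_x(\cK^\eta N)+\eta(x-y)\nabla v(x):D_tN(y).
\end{gather*}
With $q=-\Delta^{-1}\dv\dv(\eta*D_tN)$, we claim that
\begin{gather}
D_tu+u\cdot\nabla v+\dv Q+\nabla q=0,\label{A1}\\
D_t\kappa_1+Q:\nabla v+R:\nabla u=-\dv\Psi+\int\big(H(x,y)-H(y,x)\big)\,dy .\label{A2}
\end{gather}

Both $v$ and the kernel are divergence free. Hence
\[
D_tu=\int\big(\cK^\eta D_tN+\tilde v\cdot\nabla_x\cK^\eta N\big)dy,\qquad\dv X=u\cdot\nabla v+\int\tilde v\cdot\nabla_x\cK^\eta N\,dy,
\]
which gives \eqref{A1}. Next, $-\kappa_1(y)=\int v(x)\cdot\cK^\eta N\,dx$. Differentiate this along the flow in both variables and use the momentum equation. The result is $D_t\kappa_1(y)=-\int H(x,y)\,dx$. On the other hand,
\[
X:\nabla v=\dv\Psi-\int\tilde v\otimes\tilde v:\nabla_x(\cK^\eta N)\,dy .
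\]
Together these prove \eqref{A2}.

The last term of \eqref{A2} is a divergence, by the formula of Irving and Kirkwood \cite{IK}:
\begin{equation}\label{IK}
\int\big(H(x,y)-H(y,x)\big)dy=-\dv\int\!\!\int_0^1z\,H(x+sz,x+sz-z)\,ds\,dz .
\end{equation}
When $\eta$ is the Dirac mass, the last term of $H$ contributes nothing.

\nextpar{Removing moments in time}
Divide time into windows of length between $\eps^{-1/2}$ and $2\eps^{-1/2}$. Fix a large integer $n_0$, depending only on $n$. Choose functions in $C_c^\infty(0,1)$ dual to the monomials of degree less than $n_0$. Using them on each window, along each trajectory of $\bar v$, we obtain a tensor $N^*$ such that $N-N^*$ is orthogonal to the polynomials in $t$ of degree less than $n_0$. It vanishes near the ends of the windows, and
\[
N^*=O^h(\zeta),\qquad D_tN^*=O^h(\eps^{1/2}\zeta).
\]
The second bound uses $w_3=O^h(\eps)$.

From now on, $\eta$ is the Gaussian of width $\eps^{-1/4}$. We add the identities \eqref{A1} and \eqref{A2} for the Dirac mass and $N$ to those for $\eta$ and $-N^*$. The sums are again denoted by $u,Q,q,\kappa_1$.

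\nextpar{The terms that are estimated directly}
Expand $\tilde v$ using $v=\bar v+w$. For some $r_\infty=\eps^{-C}$,
\[
|\bar v(x)-\bar v(y)|\le\omega(|x-y|),\qquad\omega(r)=\eps\min(r,r_\infty^{3/5}r^{2/5}).
\]
We have
\begin{equation}\label{omega}
\int_1^\infty\frac{\omega}{r^2}\,dr\lesssim\eps,\qquad\int_1^\infty\frac{\omega^2}{r^2}\,dr\le C\eps^2r_\infty .
\end{equation}
All expressions are multilinear and translation invariant, so the bounds for derivatives follow from the Leibniz rule. The kernels $\cK$ and $z\otimes\nabla\cK$ are distributions of finite order near $0$, and they are bounded by $C|z|^{-4}$ elsewhere.

By \eqref{omega}, the terms of $X$, $\Psi$ and the current in \eqref{IK} with exactly one factor $\bar v$ are $O^h(\eps\zeta)$. Those with $R$ are $O^h(a^2\zeta)$.

The kernels $\cK^\eta$, $z\otimes\nabla\cK^\eta$ and $\nabla\eta$ have $L^1$ norm at most $C\eps^{1/4}$, and $\|z\eta\|_{L^1}\le C\eps^{-1/4}$. So the Gaussian parts of $u,Q,\kappa_1$, and the Gaussian currents without a factor $\bar v$, are $O^h(a^2\zeta)$.

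In the terms with the kernel $\cK$ which contain only $w$ and $N$, replace $z=x-y$ by $(0,0,z_3)$ in the arguments of $w$ and $N$. The error is $O^h(\eps\zeta)$, since $\int_1^\infty\min(1,\eps r)r^{-2}\,dr\lesssim\eps$. On tensors which depend only on $x_3$ and have $N_{33}=0$, the operator $-\mathbb P\dv$ equals $-\partial_3N\be_3$. Hence the Dirac parts satisfy
\[
u=-\partial_3N\be_3+O^h(\eps\zeta),\qquad X=2\,\partial_3w\odot N\be_3+O^h(\eps\zeta).
\]
On any tensor depending only on $x_3$, the third component of $\mathbb P\dv$ vanishes. Applying this to $N-\eta*N^*$ gives $u_3=O^h(\eps\zeta)$ for the sum.

After the replacement, the corresponding term of $\Psi$ is zero. Indeed, a first order differential operator acts on a function which vanishes to second order at $z=0$. The same holds for the terms $z_l\partial_i\cK$ in \eqref{IK} with $i=1,2$, after integration by parts in $z_i$. The terms with $i=3$ contain $w_3=O^h(\eps)$.

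It remains to treat the currents which are quadratic in $\bar v$. Regroup them as the currents with kernel $\cK-\cK^\eta$ acting on $N$, and those with kernel $\cK^\eta$ acting on $N-N^*$. The first kernel decays rapidly beyond $|z|=\eps^{-1/4}$, so its currents are $O^h(\eps\zeta)$.

Denote the remaining terms by $\Psi_0$ and $H_0$, and their contribution to \eqref{A2} by $g_0$. Computing the divergence under the integral and using \eqref{omega}, we find that $g_0$ and $\nabla\Psi_0$ are $O^h(\eps^2\zeta)$. The currents themselves may be large, and this is where the vanishing moments are needed.

\nextpar{Comparison with analytic trajectories}
We adapt the time analyticity of Euler trajectories, see \cite{CVW}. Consider a window starting at $t=0$, and let $\mathcal X_t$ be the flow of $\bar v$. By \eqref{accel},
\begin{gather*}
\ddot{\mathcal X}=F(\mathcal X,\dot{\mathcal X})+O(\eps),\\
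F(\mathcal X,\mathcal V)(x)=\int\cK^\eta\big(\mathcal X(x)-\mathcal X(y)\big)\big(\mathcal V(x)-\mathcal V(y)\big)^{\otimes2}dy .
\end{gather*}
The entries of $\cK^\eta$ are linear combinations of third derivatives of $\int_0^{\eps^{1/4}}e^{-s^2z\cdot z}\,ds$. They are entire. For $|\operatorname{Im}z|\le\frac12|\operatorname{Re}z|$ they satisfy $|\nabla^j\cK^\eta|\le C_j(1+|z|)^{-4-j}$.

For complex periodic maps, put $\|Y\|_\omega=\sup|Y(x)-Y(y)|/\omega(|x-y|)$. On the set where $\|\mathcal V\|_\omega<2$ and $\|\mathcal X-\mathrm{id}\|_\omega<(10\eps)^{-1}$, the map $F$ is holomorphic. By \eqref{omega}, it satisfies $\|\nabla F\|_0\lesssim\eps^2$ and $\|F\|_0\lesssim\eps^2r_\infty$ there. Hence $\|F\|_\omega\lesssim\eps$.

The Cauchy theorem in this Banach space, taken modulo constants, now solves $\ddot{\mathcal Y}=F(\mathcal Y,\dot{\mathcal Y})$ with the initial data of $\mathcal X$. The constants are recovered by integration. The solution is holomorphic and stays in the above set for complex $|t|\le\eps^{-3/4}$. In the supremum norm, the Lipschitz constants of $F$ in its two arguments are $\lesssim\eps^2$ and $\lesssim\eps$. Gronwall's inequality therefore gives, on the window,
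\begin{equation}\label{compare}
|\mathcal X-\mathcal Y|+|\dot{\mathcal X}-\dot{\mathcal Y}|\lesssim1 .
\end{equation}

\nextpar{The large scales}
Let $\bar g(x)$ be the mean of $g_0(\mathcal X_t(x),t)$ over the window. We claim that, for smooth periodic $h$,
\begin{equation}\label{dual}
\Big|\int\bar g\,h\Big|\lesssim\eps\zeta\,\|\nabla h\|_{L^1},
\end{equation}
where both integrals are over a period cell. The integral on the left is the time average of $\int g_0\,h\circ\mathcal X_t^{-1}$.

The part with $H_0$ equals $\iint(h(x)-h(y))H_0(\mathcal X_tx,\mathcal X_ty)$. In the kernel and in the velocity differences, replace $\mathcal X,\dot{\mathcal X}$ by $\mathcal Y,\dot{\mathcal Y}$. Keep the factor $(N-N^*)(\mathcal X_ty,t)$. We have $\|h-h(\cdot-z)\|_{L^1}\le|z|\|\nabla h\|_{L^1}$. By \eqref{omega} and \eqref{compare}, the error is bounded by the right side of \eqref{dual}.

In the part with $\dv\Psi_0$, first replace $h\circ\mathcal X_t^{-1}$ by $h\circ\mathcal Y_t^{-1}$. Their $L^1$ distance is $\lesssim\|\nabla h\|_{L^1}$, by \eqref{compare} and because both maps have gradient close to $\Id$. Integration by parts and a change of variables then give
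\[
\int\nabla h\cdot\operatorname{adj}(\nabla\mathcal Y_t)\,\Psi_0(\mathcal Y_t,t).
\]
Replace $\Psi_0(\mathcal Y_t,t)$ by $\Psi_0(\mathcal X_t,t)$, using the bound on $\nabla\Psi_0$. In the integral defining the latter, make the same replacement as for $H_0$. All these errors obey \eqref{dual}.

In both resulting expressions, $(N-N^*)(\mathcal X_ty,t)$ is multiplied by a function which is holomorphic for $|t|\le\eps^{-3/4}$. We may subtract its Taylor polynomial of degree $n_0-1$. By Cauchy's estimates and \eqref{omega}, the time average is $\lesssim\eps^{n_0/4}r_\infty\zeta\|\nabla h\|_{L^1}$. For large $n_0$ this proves \eqref{dual}.

By the Hahn--Banach theorem, $\bar g=\dv Y$ with $\|Y\|_0\lesssim\eps\zeta$. We make this choice as a function of $\bar g$ alone. Replacing $Y$ by $P_\eps Y+(1-P_\eps)\nabla\Delta^{-1}\bar g$, we obtain $Y=O^h(\eps\zeta)$. Push $Y$ forward by $\mathcal X_t$, so that its divergence is $\bar g\circ\mathcal X_t^{-1}$.

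The primitive $\kappa_0$ of $g_0-\bar g\circ\mathcal X_t^{-1}$ along the trajectories of $\bar v$ vanishes at both ends of the window. It has zero spatial mean, and it is $O^h(\eps^{3/2}\zeta)$. On the whole time interval we have
\[
g_0=D_t\kappa_0+\dv(Y-\kappa_0w).
\]
With $\kappa_2=\kappa_1-\kappa_0$, the identity \eqref{A2} has become
\[
D_t\kappa_2+Q:\nabla v+R:\nabla u+\dv\varphi_2=0,\qquad\varphi_2=O^h(a^2\zeta).
\]

\nextpar{The quadratic terms}
Decompose $u=\sum_{j\ge0}u^j$ and $q=\sum_{j\ge0}q^j$ into frequencies comparable to $2^{-j}$, with all higher frequencies included in $j=0$. From their formulas, $u^j$ and $\nabla q^j$ are $O^h(2^{-j}\zeta)$. Also $q^j=O^h(\zeta)$, and $u^j=\curl A^j$ with $A^j=O^h(\zeta)$. Therefore
\[
u\cdot\nabla q=\dv\varphi_3,\qquad\varphi_3=\sum_{i\le j}q^iu^j+\sum_{i>j}A^j\times\nabla q^i=O^h(\zeta^2).
\]
Set
\begin{gather*}
v'=v+u,\qquad R'=R+Q-u\otimes u,\qquad\kappa'=\kappa+\kappa_2-\tfrac12|u|^2,\\
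\varphi'=\varphi+\varphi_2-\varphi_3-\kappa'u-Qu+\tfrac12|u|^2u .
\end{gather*}
The momentum equation follows from \eqref{A1}. The energy equation follows from the identity for $\kappa_2$ and from \eqref{A1} multiplied by $u$. Since $\fint(v\cdot u+\kappa_2)=0$, the new state is equivalent to the old one. The estimates above give (a).

For (b), use the same construction in the classes $O_\Lambda$, without replacing $z$ by $(0,0,z_3)$. Now $D_tN^*=O_\Lambda(\Lambda\zeta)$, and the singular part of each kernel costs a fixed power of $\Lambda$. Apart from $D_tN$ in the stress, every term contains a factor $O_\Lambda(\Lambda^C\zeta)$. This proves (b). \qed

\end{document}
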